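\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newcommand{\R}{{\mathbb R}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\HA}{H_{\bf A}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\EQ}{E^{\rm Q}}
\newcommand{\Ec}{E^{\rm Q}_{\rm conf}}
\newcommand{\EM}{E^{\rm MTF}}
\newcommand{\ES}{E^{\rm STF}}
\newcommand{\Eg}{E^{\rm grad}}
\newcommand{\esc}{e_{\rm sc}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title[The gradient correction in strong magnetic fields]{The gradient correction for atoms and molecules in strong magnetic fields}
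\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We calculate the leading correction to the magnetic Thomas-Fermi energy of large neutral atoms and molecules for $Z^{7/4}\lesssim B\ll Z^3$. Besides the Scott term there is an explicit negative term of order $B^{4/5}Z^{3/5}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}~\\
In the outer layers of a neutron star the magnetic forces on the electrons of a heavy atom compete with the Coulomb forces. Lieb, Solovej and Yngvason \cite{LSY1,LSY2} determined the energy of such an atom to leading order. This paper is about the next order.

Let ${\bf A}(x)=\frac B2(-x_2,x_1,0)$, ${\bf p}=-i\nabla$, and let $\HA=({\bf p}+{\bf A})^2+B\sigma_3$ be the Pauli operator on $L^2(\R^3,{\mathbb C}^2)$. A neutral molecule with $K$ nuclei of total charge $Z\in{\mathbb N}$ has the Hamiltonian
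\begin{equation}
H=\sum_{j=1}^Z\big(\HA^{(j)}-W(x^{(j)})\big)+\sum_{i<j}\frac1{|x^{(i)}-x^{(j)}|},\qquad
W(x)=\sum_{\nu=1}^K\frac{Z_\nu}{|x-X_\nu|},
\end{equation}
on $\wedge^Z L^2(\R^3,{\mathbb C}^2)$. The bottom of its spectrum is denoted by $\EQ$. We take
\begin{equation}
Z_\nu=\lambda_\nu Z,\qquad X_\nu=\ell\,Y_\nu,\qquad \ell:=Z^{1/5}B^{-2/5},
\end{equation}
with fixed $\lambda_\nu>0$, $\sum\lambda_\nu=1$, and fixed distinct points $Y_\nu\in\R^3$. The length $\ell$ is the size of an atom when $Z^{4/3}\ll B\ll Z^3$. The atomic case is $K=1$, $X_1=0$.

Write $D(f)=\frac12\iint f(x)f(y)|x-y|^{-1}dxdy$. The magnetic Thomas-Fermi (MTF) energy is
\begin{equation}\label{eq:MTF}
\EM=\inf\Big\{\int\big(\tau_B(\sigma)-W\sigma\big)dx+D(\sigma)\ \Big|\ \sigma\ge0,\ \int\sigma\le Z\Big\},
\end{equation}
where $\tau_B(\sigma)=\sup_{v\ge0}(\sigma v-P_B(v))$ and
\begin{equation}
P_B(v)=\frac{B}{3\pi^2}v^{3/2}+P^>_B(v),\qquad P_B^>(v)=\frac{2B}{3\pi^2}\sum_{j\ge1}(v-2jB)_+^{3/2}.
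\end{equation}
By \cite{LSY2}, $\EQ/\EM\to1$ when $Z\to\infty$ and $B/Z^3\to0$. For $B=0$ the next term is the Scott correction $\frac14\sum Z_\nu^2$ \cite{Hu,SW,IS}, and for atoms also the third term was found \cite{FS}. For strong fields the most precise result is due to Ivrii \cite[Theorem 0.2]{Iv1}. It is quoted in the following form in \cite[Theorem 1.2]{Ha}; see \cite{Iv2} for a detailed account, including molecules.

\begin{thm}[Ivrii]\label{thm:Ivrii}~\\
For a neutral atom and $B\le Z^3$,
$$
\big|\EQ-\EM-\tfrac14Z^2\big|\le CZ^{4/3}(Z+B)^{1/3}+CB^{4/5}Z^{3/5}.
$$
\end{thm}

To discuss this estimate we introduce
\begin{equation}
\cE:=Z^2/\ell,\qquad h:=(B/Z^3)^{1/5},\qquad \cG:=h^2\cE=B^{4/5}Z^{3/5}.
\end{equation}
For $Z^{4/3}\ll B\ll Z^3$ the total energy is of order $\cE$. There are two regimes.
\begin{itemize}
\item $\mathbf{B\ll Z^{7/4}}$.\\
Here $\cG\ll Z^2$. By Theorem~\ref{thm:Ivrii} the leading correction is the Scott term, which comes from the innermost electrons.
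\item $\mathbf{Z^{7/4}\lesssim B\ll Z^3}$.\\
Here the remainder in Theorem~\ref{thm:Ivrii} is at least as large as the Scott term. Heuristically, the atom is a bundle of one-dimensional Fermi gases along the field lines, each with about $h^{-1}$ electrons. This suggests a correction of relative size $h^2$, i.e.\ of order $\cG$, coming from the whole atom.
\end{itemize}
A formal expansion by Tomishima and Shinjo \cite{TS} produces the term $-\frac13\int|\partial_3\sqrt\rho|^2$. Hainzl \cite{Ha} observed that this term is of order $\cG$, and also that adding it to the Thomas-Fermi functional makes the functional unbounded below. To our knowledge it has remained open whether $\EQ$ contains a term of order $\cG$, and what the leading correction is in the second regime. We settle this for neutral atoms and molecules.

\subsection{Results on the energy}~\\
Omitting $P_B^>$ in \eqref{eq:MTF} replaces $\tau_B(\sigma)$ by $\frac{4\pi^4}{3B^2}\sigma^3$ and defines the strong field energy $\ES$. This problem has a unique minimiser, which we always denote by $\rho$. It satisfies (see \cite[Section 4]{LSY2} and \cite{Li2})
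\begin{equation}\label{eq:TF}
\int\rho=Z,\qquad \phi:=W-\rho*|x|^{-1}\ge0,\qquad \rho=\frac B{2\pi^2}\sqrt\phi .
\end{equation}
By scaling, $\phi(x)=Z\ell^{-1}V(x/\ell)$, where $V$ does not depend on $Z$ and $B$. The set $\Omega=\{0<V<\infty\}$ is bounded, and for an atom it is a punctured ball whose radius we call $R_0$. Define
\begin{equation}\label{eq:grad}
\Eg:=\frac13\int|\partial_3\sqrt\rho|^2dx=\frac{\cG}{96\pi^2}\int_\Omega\frac{(\partial_3V)^2}{V^{3/2}}\,dy .
\end{equation}
The last integral is a finite positive constant, see Lemma~\ref{lem:V}. We consider sequences $(Z,B)=(Z_n,B_n)$ with
\begin{equation}\label{eq:seq}
Z\to\infty,\qquad B\ge Z^{5/3},\qquad B/Z^3\to0 .
\end{equation}

\begin{thm}\label{thm:main}~\\
Let $c_*=\zeta(3/2)/(12\sqrt2)$, where $\zeta$ is the Riemann zeta function. Along every sequence satisfying \eqref{eq:seq},
\begin{align}
\EQ&=\EM+\frac14\sum_\nu Z_\nu^2-\Eg+o(Z^2+\cG)\label{eq:main1}\\
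&=\ES+\sum_\nu\Big(\frac{Z_\nu^2}4-c_*\frac{Z_\nu^3}{\sqrt B}\Big)-\Eg+o(Z^2+\cG).\label{eq:main2}
\end{align}
\end{thm}

For an atom the new term can be expressed by the radius, and one formula covers all fields for which MTF-theory is valid.

\begin{cor}\label{cor:atom}~\\
For a neutral atom with $Z\to\infty$ and $B/Z^3\to0$,
$$
\EQ=\EM+\frac{Z^2}4-\frac{R_0^3}{54\pi^2}\,B^{4/5}Z^{3/5}+o\big(Z^2+B^{4/5}Z^{3/5}\big).
$$
\end{cor}

Thus the remainder $B^{4/5}Z^{3/5}$ in Theorem~\ref{thm:Ivrii} is sharp, and the correction to MTF-theory changes sign when $B$ is a certain multiple of $Z^{7/4}$.

\begin{remark}~\\
No assumption is made on the geometry of the molecule. Among the explicit terms in \eqref{eq:main1}, only $\Eg$ can change when the molecule is rotated relative to the field. Neutrality is used through the fact that $\phi$ vanishes to fourth order at the surface of the molecule, and positive ions are not treated. The value $\frac14$ of the Scott coefficient is deduced from Theorem~\ref{thm:Ivrii}, which is not needed for Theorem~\ref{thm:main} if $B\gg Z^{24/13}$.
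\end{remark}

\subsection{Confinement}~\\
The operator $\HA-p_3^2$ has spectrum $\{0,2B,4B,\dots\}$. Let $\Pi_0$ be the projection on its kernel, the lowest Landau band, and let $\Pi_>=1-\Pi_0$. Denote by $\Ec$ the infimum of $\langle\psi,H\psi\rangle$ over normalised $\psi$ in the range of $\Pi_0^{\otimes Z}$.

\begin{thm}\label{thm:conf}~\\
Along every sequence satisfying \eqref{eq:seq},
$$
\Ec=\ES-\Eg+o(\cG).
$$
\end{thm}

The bound $|\Ec-\ES|\le C\cG$ for atoms is stated in \cite{Ha}. Theorems~\ref{thm:main} and~\ref{thm:conf} together give the asymptotic cost of confinement,
\begin{equation}\label{eq:cost}
\Ec-\EQ=(c_*+o(1))\sum_\nu Z_\nu^3B^{-1/2}\qquad\text{for }Z^{5/3}\le B\ll Z^{24/13}.
\end{equation}
This is the size of the term $(B/Z^{4/3})^{-9/10}\cE$ in the confinement estimate of Fournais \cite{Fo}.

We pass from the lowest band to the full operator by the main idea of \cite{Fo}: the commutator of $\Pi_0$ with a Coulomb potential is bounded by a decaying potential rather than by a constant. By \eqref{eq:cost}, the higher bands can contribute more than the terms we are looking for, so they cannot be discarded. The commutator estimate shows instead that their whole contribution comes from small balls around the nuclei, where it is determined by scaling.

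\subsection{Organisation of the paper}~\\
Section~\ref{sec:ineq} collects known inequalities and reduces the problem to one particle. Section~\ref{sec:1D} treats a single field line. It uses classical tools: the Riccati equation for a local reflection coefficient \cite{Br}, the logarithm of the Jost function \cite{ZF}, and contour integration of the WKB Green function \cite{KS}. The one-dimensional coefficient $-\frac13$ is well known from formal expansions, see e.g.\ \cite{HKM}. Theorem~\ref{thm:conf} is proved in Section~\ref{sec:conf}. In Section~\ref{sec:high} we include the higher bands. As in work on the Scott correction, e.g.\ \cite{SSS}, the contribution of a nucleus is defined through a cut-off hydrogen problem. It is evaluated in Section~\ref{sec:F}. The appendix contains the estimates on $V$.

\section{Useful inequalities}\label{sec:ineq}

From now on \eqref{eq:seq} is assumed, and estimates are understood to hold for all but finitely many members of the sequence. Constants $C,c>0$ may depend on the $\lambda_\nu$ and $Y_\nu$. We will often use
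$$
B=Z^{1/2}\ell^{-5/2},\qquad h=(Z\ell)^{-1/2},\qquad \cG=Z\ell^{-2}=B\sqrt{Z\ell},
$$
and that $h$, $Z^{1/3}\ell$ and $Z/(B\ell)$ tend to zero. We write $d(x)=\min_\nu|x-X_\nu|$ and $\delta(y)=\min_\nu|y-Y_\nu|$.

A \emph{density matrix} is an operator $0\le\gamma\le1$ on $L^2(\R^3,{\mathbb C}^2)$ with $\tr(1+\HA)\gamma<\infty$. Its density is $\rho_\gamma$. For a real potential $v$ put
$$
e[v]=\inf_\gamma\tr(\HA-v)\gamma,\quad e_0[v]=\inf_{\gamma\le\Pi_0}\tr(\HA-v)\gamma,\quad \esc[v]=-\frac B{3\pi^2}\int v_+^{3/2}.
$$
By \eqref{eq:TF},
\begin{equation}\label{eq:ESTF}
\ES=\esc[\phi]-D(\rho).
\end{equation}

\begin{prop}\label{prop:known}~
\begin{enumerate}[\normalfont(i)]
\item \emph{(Magnetic Lieb-Thirring inequality \cite[Theorem 2.1]{LSY2}.)}
\begin{equation}\label{eq:LT}
e[v]\ge-CB\int v_+^{3/2}-C\int v_+^{5/2}.
\end{equation}
\item \emph{(Lieb-Oxford inequality \cite{LO}.)} The electronic repulsion in a normalised state with density $\rho_\psi$ is at least $D(\rho_\psi)-C\int\rho_\psi^{4/3}$.
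\item \emph{(Lieb's variational principle \cite{Li1}.)} A density matrix $\gamma$ with $\tr\gamma=Z$ is the one-particle density matrix of a mixed $Z$-fermion state whose electronic repulsion is at most $D(\rho_\gamma)$.
\end{enumerate}
\end{prop}

Taking for $v$ a small multiple of $\min(B^{-2}\rho_\gamma^2,\rho_\gamma^{2/3})$ in \eqref{eq:LT} gives
\begin{equation}\label{eq:LTkin}
\tr\HA\gamma\ge c\int\min\big(B^{-2}\rho_\gamma^3,\rho_\gamma^{5/3}\big).
\end{equation}
We will also use the Hardy-Littlewood-Sobolev inequality $0\le D(f)\le C\|f\|_{6/5}^2$.

\begin{lemma}\label{lem:red}~\\
For every density matrix $\gamma$ with $\tr\gamma\le Z$,
$$
e[\phi]-o(\cG)\ \le\ \EQ+D(\rho)\ \le\ \tr(\HA-\phi)\gamma+D(\rho_\gamma-\rho).
$$
The same holds with $\Ec,e_0$ in place of $\EQ,e$, provided $\gamma\le\Pi_0$.
\end{lemma}

\begin{proof}
We use the identity
\begin{equation}\label{eq:lin}
\tr(\HA-W)\gamma+D(\rho_\gamma)=\tr(\HA-\phi)\gamma+D(\rho_\gamma-\rho)-D(\rho).
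\end{equation}
If $\tr\gamma=Z$, the upper bound follows from Proposition~\ref{prop:known}(iii). Otherwise take a projection $\pi_m\le\Pi_0$ of rank $m>Z$ whose orbitals are so spread out in $x_3$ that $\tr\HA\pi_m+D(\rho_{\pi_m})\le1$. Apply the bound to the convex combination of $\gamma$ and $\pi_m$ which has trace $Z$, and let $m\to\infty$.

In particular $\EQ\le\Ec\le0$, so for the lower bound we need only consider $\psi$ with $\langle\psi,H\psi\rangle\le\cE$. Let $\gamma$ be the one-particle density matrix of $\psi$. Since $W\le Z/d$, \eqref{eq:LT} gives
$$
\tr\HA\gamma\le2\cE-\tr(\HA-2W)\gamma\le4\cE-e\big[2(Z/d-Z/\ell)_+\big]\le C\cE .
$$
We apply H\"older's inequality and \eqref{eq:LTkin} on $\{\rho_\gamma\le B^{3/2}\}$ and on its complement:
$$
\int\rho_\gamma^{4/3}\le CZ^{5/6}(B^2\cE)^{1/6}+C(Z\cE)^{1/2}=C\big(Z^{1/3}\ell+(Z^{1/3}\ell)^{3/2}\big)\cG=o(\cG).
$$
Proposition~\ref{prop:known}(ii) and \eqref{eq:lin} now give the lower bound.
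\end{proof}

The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:V}~\\
The function $V$ has compact support, is $C^2$ away from the points $Y_\nu$ and is smooth in $\Omega$. The difference $V-\lambda_\nu|y-Y_\nu|^{-1}$ is bounded near $Y_\nu$. Furthermore,
\begin{equation}\label{eq:V}
V\le C\delta^{-1},\qquad|\nabla V|\le C\delta^{-5/4}V^{3/4},\qquad|\nabla^2V|\le C\delta^{-5/2}V^{1/2},
\end{equation}
and
\begin{equation}\label{eq:vol}
\int_\Omega|\nabla V|^2V^{-3/2}\,dy=\frac4\pi|\Omega|.
\end{equation}
\end{lemma}

\section{Semiclassics on a field line}\label{sec:1D}

\subsection{The reflection coefficient}~\\
In this section $h>0$ is a free parameter and $L=-h^2\partial_t^2-U(t)$ on $L^2(\R)$. We assume that $U\in C^2(\R)$ is non-negative and equal to a constant $U_\infty$ outside a compact interval. For $\Im z>0$ define, with the principal square root,
$$
k=\sqrt{U+z},\qquad q=\frac{k'}{2k}=\frac{U'}{4k^2},\qquad w=\frac q{2ik}=\frac{U'}{8ik^3}.
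$$
Let $f$ be the solution of $Lf=zf$ which equals $\exp(it\sqrt{U_\infty+z}/h)$ for large $t$. Since $h^2\Im(f'\bar f)(t)=\Im z\int_t^\infty|f|^2$, the function $m=hf'/f$ is well defined and $\Im m>0$. Put
$$
\alpha=\frac{ik-m}{ik+m}.
$$
It vanishes for large $t$, and the equation $hm'=-k^2-m^2$ becomes
\begin{equation}\label{eq:ric}
\alpha'=-\frac{2ik}h\alpha+q(1-\alpha^2).
\end{equation}
Therefore
\begin{equation}\label{eq:duh}
\alpha(t)=-\int_t^\infty\exp\Big(\frac{2i}h\int_t^sk\Big)\,q(s)\big(1-\alpha(s)^2\big)ds,
\end{equation}
where the exponential has modulus at most one.

We have two bounds that do not depend on $h$:
\begin{equation}\label{eq:apriori}
|\alpha|\le4\quad\text{if }\Re z=0,\qquad\qquad|\alpha|\le2\|q\|_1\quad\text{if }\|q\|_1<\tfrac12 .
\end{equation}
For the first, $U\ge0$ gives $\arg k\le\pi/4$, and hence $|1+\alpha|=2|k|/|ik+m|\le2|k|/\Re k\le2\sqrt2$. The second follows from \eqref{eq:duh} by a continuity argument in $t$. It applies for large $|z|$, since $\|q\|_1=O(|z|^{-1})$.

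For large $S$, let ${\mathcal C}_S$ be the path which runs from $-S$ to $iS$ along a quarter circle and then down the imaginary axis to $0$.

\subsection{The sum of the eigenvalues}~\\
We write $\tr[L]_-$ for the sum of the absolute values of the negative eigenvalues.

\begin{prop}\label{prop:trace}~\\
Suppose that $U_\infty=0$ and that
$$
J[U]:=\int_{\{U>0\}}\big(|U''|U^{-1/2}+U'^2U^{-3/2}\big)dt<\infty .
$$
Then
$$
\tr[L]_-=\frac2{3\pi h}\int U^{3/2}dt+\frac h{48\pi}\int_{\{U>0\}}\frac{U'^2}{U^{3/2}}\,dt+h\,{\mathcal R}_h[U],
$$
where $|{\mathcal R}_h[U]|\le CJ[U]$ with a universal constant $C$, and ${\mathcal R}_h[U]\to0$ as $h\to0$.
\end{prop}

\begin{proof}
To the left of $\supp U$ we have $f=a(z)e^{i\sqrt z\,t/h}+b(z)e^{-i\sqrt z\,t/h}$. Recall the standard properties of the Jost function $a$. The product $\sqrt z\,a(z)$ is an entire function of $\sqrt z$. On the negative axis $a$ is real, and its zeros there are simple and are exactly the negative eigenvalues of $L$.

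The function $(ikf+hf')/(2ik)$ equals $ae^{i\sqrt z\,t/h}$ far to the left and $e^{i\sqrt z\,t/h}$ far to the right. Its logarithmic derivative is $ik/h-q+q\alpha$. As $\int q\,dt=0$, we get $a=e^\Lambda$ with
$$
\Lambda(z)=-\frac ih\int(k-\sqrt z)\,dt-\int q\alpha\,dt .
$$
This function is analytic in the upper half plane and tends to zero at infinity by \eqref{eq:apriori}. It extends to $(-\infty,0]$ with at most logarithmic singularities at the eigenvalues and at $0$. For $s<0$, $-\pi^{-1}\Im\Lambda(s+i0)$ is the number of eigenvalues below $s$.

We integrate this number over $-S<s<0$. The first term of $\Lambda$ gives $\frac2{3\pi h}\int U^{3/2}$. For the second term we deform the path to ${\mathcal C}_S$. The arc contributes $O(S^{-1})$ by \eqref{eq:apriori}, and hence
\begin{equation}\label{eq:exact}
\tr[L]_-=\frac2{3\pi h}\int U^{3/2}dt-\frac1\pi\Re\int_0^\infty\Big(\int q\alpha\,dt\Big)_{z=i\eta}d\eta .
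\end{equation}

By \eqref{eq:ric}, $q\alpha=hw\big(q(1-\alpha^2)-\alpha'\big)$. An integration by parts gives
$$
\int q\alpha\,dt=h\int wq\,dt+h\int(w'\alpha-wq\alpha^2)\,dt .
$$
The integrands vanish almost everywhere on $\{U=0\}$. Where $U>0$,
$$
\int_0^\infty wq\,d\eta=\frac{U'^2}{32i}\int_0^\infty\frac{d\eta}{(U+i\eta)^{5/2}}=-\frac{U'^2}{48\,U^{3/2}},
$$
which gives the second term of the assertion. Finally,
$$
|w'|+|wq|\le C\Big(\frac{|U''|}{(U+\eta)^{3/2}}+\frac{U'^2}{(U+\eta)^{5/2}}\Big),
$$
and the integral of the right side over $t$ and $\eta$ is at most $CJ[U]$. Since $|\alpha|\le4$, this proves the bound on ${\mathcal R}_h$. For fixed $t$ and $\eta>0$ we have $\Im k>0$, so $\alpha\to0$ as $h\to0$ by \eqref{eq:duh}. Dominated convergence gives ${\mathcal R}_h[U]\to0$.
\end{proof}

\subsection{Local densities}~\\
For the upper bounds we need pointwise information, but only for strictly positive potentials.

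\begin{prop}\label{prop:local}~\\
Suppose that $U$ is smooth and $\inf U>0$. Let $P=1_{(-\infty,0)}(L)$, and let $n_0(t)$ and $n_1(t)$ be the diagonals of the kernels of $P$ and $LP$. Then, as $h\to0$,
\begin{align*}
n_0&=\frac{\sqrt U}{\pi h}+O(h),\\
n_1&=-\frac{2U^{3/2}}{3\pi h}-\frac h{48\pi}\frac{U'^2}{U^{3/2}}-\frac h{12\pi}\Big(\frac{U'}{\sqrt U}\Big)'+O(h^2).
\end{align*}
The remainders are uniform in $t$. They depend only on upper bounds for $1/U$, $\|U\|_{C^4}$ and the diameter of $\supp U'$.
\end{prop}

\begin{proof}
Let $z\in{\mathcal C}_S$ with $S$ large, so that $|k|^2$ is comparable to $1+|z|$. Define
$$
w_2=-\frac{w'}{2ik},\qquad w_3=-\frac{w_2'+qw^2}{2ik},\qquad\alpha_0=hw+h^2w_2+h^3w_3 .
$$
Then
$$
\alpha_0'+\frac{2ik}h\alpha_0-q(1-\alpha_0^2)=h^3w_3'+q(\alpha_0^2-h^2w^2)=O(h^3|k|^{-5}),
$$
and this error is supported in $\supp U'$. We subtract from \eqref{eq:ric}, integrate as in \eqref{eq:duh} and use \eqref{eq:apriori}:
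$$
|\alpha-\alpha_0|(t)\le C\int_t^\infty|q|\,|\alpha-\alpha_0|\,ds+Ch^3(1+|z|)^{-5/2}.
$$
By Gronwall's lemma, $\alpha=hw+h^2w_2+O(h^3|k|^{-5})$. Reflecting $t$, the quantity $\check\alpha$ formed from the solution that decays at $-\infty$ satisfies $\check\alpha=-hw+h^2w_2+O(h^3|k|^{-5})$.

The diagonal of the kernel of $(L-z)^{-1}$ is $G=-1/(h(m+\check m))$, where $m=ik(1-\alpha)/(1+\alpha)$ and $\check m=ik(1-\check\alpha)/(1+\check\alpha)$. Thus
$$
G=\frac i{2hk}\,\frac{(1+\alpha)(1+\check\alpha)}{1-\alpha\check\alpha}
=\frac i{2hk}+ih\Big(\frac{U''}{16k^5}-\frac{5U'^2}{64k^7}\Big)+O(h^2|k|^{-6}).
$$
For fixed $t$, $G$ is the Borel transform of the local spectral measure. Since $G$ is bounded on the imaginary axis, this measure gives mass $O(s)$ to $[-s,s]$. So Fubini's theorem applies, and $n_j=\pi^{-1}\Im\int_{{\mathcal C}_S}z^jG\,dz$ for $j=0,1$.

The term $i/(2hk)$ gives the leading terms, and the remainder gives $O(h^2)$ uniformly in $S$. The middle term contributes $O(h)$ to $n_0$. As $S\to\infty$,
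$$
\int_{{\mathcal C}_S}zk^{-5}dz\to-\tfrac43U^{-1/2},\qquad\int_{{\mathcal C}_S}zk^{-7}dz\to-\tfrac4{15}U^{-3/2}.
$$
Its contribution to $n_1$ is therefore $\frac h\pi\big(\frac1{48}U'^2U^{-3/2}-\frac1{12}U''U^{-1/2}\big)$, which equals the stated expression.
\end{proof}

\section{Proof of Theorem~\ref{thm:conf}}\label{sec:conf}

\subsection{Decomposition into field lines}~\\
We first remove the singularities of $\phi$. In this section $r,r_1,\dots,r_K$ are any lengths, depending on $Z$ and $B$, such that
\begin{equation}\label{eq:r}
r\ge B^{-1/2},\qquad r/\ell\to0,\qquad C^{-1}r\le r_\nu\le Cr .
\end{equation}
Fix a smooth function $0\le\theta\le1$ on $\R^3$ which is $1$ for $|x|\le\frac12$ and $0$ for $|x|\ge1$. Define $\tilde\phi$ and $\tilde V$ by
\begin{equation}\label{eq:tildephi}
\tilde\phi(x)=\phi(x)+\sum_\nu\theta\Big(\frac{x-X_\nu}{r_\nu}\Big)\Big(\frac{Z_\nu}{r_\nu}-\phi(x)\Big)=\frac Z\ell\tilde V(x/\ell).
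\end{equation}
In the balls $|x-X_\nu|\le r_\nu$, $\tilde\phi$ is comparable to $Z/r$ and its derivatives of order $j\le2$ are $O(Zr^{-1-j})$. So $\tilde V\in C^2(\R^3)$ satisfies \eqref{eq:V} with $\delta+r/\ell$ in place of $\delta$. In particular,
\begin{gather}
|\nabla^j\tilde\phi|\le CZ(d+r)^{-1-j},\qquad j=0,1,2,\label{eq:der}\\
|\nabla^2\tilde V|\,\tilde V^{-1/2}+|\nabla\tilde V|^2\,\tilde V^{-3/2}\le C\delta^{-5/2}\quad\text{in }\Omega.\label{eq:dom}
\end{gather}
The bound \eqref{eq:dom} also holds for $V$, and its right side is integrable over $\Omega$. The weight $d+r$ varies slowly on the magnetic length scale:
\begin{equation}\label{eq:temp}
\frac{d(x)+r}{d(x')+r}\le1+\sqrt B\,|x-x'|.
\end{equation}
The size of the density at distance $r$ from a nucleus, and the corresponding number of electrons, are
$$
\rho_*:=B\sqrt{Z/r},\qquad N_*:=\rho_*r^3=Z(r/\ell)^{5/2}.
$$

The projection $\Pi_0$ acts only on the spin and on $x_\perp=(x_1,x_2)$. It vanishes on spin up, and on spin down its kernel has modulus $\frac B{2\pi}e^{-B|x_\perp-x_\perp'|^2/4}$. Let $c_{x_\perp}=\sqrt{2\pi/B}\,\Pi_0(\cdot,x_\perp)$ be the associated normalised spin-down coherent states. Then
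\begin{equation}\label{eq:coh}
\Pi_0=\frac B{2\pi}\int|c_{x_\perp}\rangle\langle c_{x_\perp}|\,dx_\perp,\qquad|c_{x_\perp}(x'_\perp)|^2=g(x_\perp-x'_\perp),
\end{equation}
with $g(x_\perp)=\frac B{2\pi}e^{-B|x_\perp|^2/2}$. Define
$$
e_\parallel[v]=-\frac B{2\pi}\int_{\R^2}\tr\big[p_3^2-v(x_\perp,\cdot)\big]_-\,dx_\perp .
$$

\begin{lemma}\label{lem:lines}~\\
We have $e_0[v]\ge e_\parallel[v]$ whenever $0\le v\in L^2+L^\infty$. For $v=\phi$ and for $v=\tilde\phi$,
$$
e_\parallel[v]=\esc[v]-\Eg+o(\cG).
$$
\end{lemma}

\begin{proof}
The first statement is from \cite{LSY1}. If $\gamma\le\Pi_0$, the partial expectations $\gamma_{x_\perp}=\langle c_{x_\perp},\gamma c_{x_\perp}\rangle$ are operators on $L^2(\R)$ between $0$ and $1$. By the reproducing property of the kernel of $\Pi_0$,
$$
\tr(\HA-v)\gamma=\frac B{2\pi}\int\tr\big(p_3^2-v(x_\perp,\cdot)\big)\gamma_{x_\perp}dx_\perp\ge e_\parallel[v].
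$$

For the second statement we scale:
$$
e_\parallel[\tilde\phi]=-\frac{h\cE}{2\pi}\int\tr\big[-h^2\partial_t^2-\tilde V(y_\perp,\cdot)\big]_-dy_\perp .
$$
Proposition~\ref{prop:trace} then gives
$$
\frac{\esc[\tilde\phi]-e_\parallel[\tilde\phi]}{\cG}=\frac1{96\pi^2}\int_\Omega\frac{(\partial_3\tilde V)^2}{\tilde V^{3/2}}dy+\frac1{2\pi}\int{\mathcal R}_h\big[\tilde V(y_\perp,\cdot)\big]dy_\perp .
$$
On each field line that misses the nuclei, $\tilde V$ eventually equals the fixed function $V$. By \eqref{eq:dom} and dominated convergence, the right side tends to $\Eg/\cG$. The same argument applies to $\phi$.
\end{proof}

\subsection{A trial density matrix}~\\
To use Lemma~\ref{lem:red} we need a state whose density equals $\rho$ up to a relative error $o(h)$ in the bulk. We achieve this by gluing a spectral projection to a state with prescribed density.

\begin{prop}\label{prop:trial}~\\
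Let $\kappa>0$ and $C_1\ge0$. There are density matrices $\gamma_0\le\Pi_0$ and a constant $C$, depending also on $\kappa$ and $C_1$, such that
\begin{gather}
\tr\gamma_0\le Z-C_1N_*,\qquad\rho_{\gamma_0}\le C\rho_*,\qquad D(\rho_{\gamma_0}-\rho)\le\kappa\cG+CN_*^2/r,\label{eq:trial1}\\
\tr(\HA-\tilde\phi)\gamma_0\le\esc[\tilde\phi]-\Eg+\kappa\cG+C\big(Z^{3/2}r^{-1/2}+N_*^2/r\big).\label{eq:trial2}
\end{gather}
\end{prop}

\begin{proof}~\\
{\bf Construction on a field line.} Let $T\ge1$ be a constant, to be fixed below. Choose a smooth $\vartheta:\R\to[0,\frac\pi2]$ which equals $\frac\pi2$ on $[-T,T]$, vanishes outside $[-T-1,T+1]$ and satisfies $|\vartheta'|\le2$. Put $\omega_1=\sin\vartheta(\log V)$ and $\omega_2=\cos\vartheta(\log V)$ in $\Omega$, and $\omega_1=0$, $\omega_2=1$ elsewhere. Then $\omega_1\in C_0^\infty(\Omega)$. With $\Omega_T=\{y\in\Omega:|\log V|\ge T\}$ we have
\begin{equation}\label{eq:omega}
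|\nabla\omega_1|^2+|\nabla\omega_2|^2\le4V^{-2}|\nabla V|^2\,1_{\Omega_T},\qquad\omega_2=0\ \text{ in }\Omega\setminus\Omega_T .
\end{equation}
Choose a smooth function $U>0$ on $\R^3$ which equals $V$ near $\supp\omega_1$ and equals $1$ outside a compact set. Eventually $\tilde V=V=U$ near $\supp\omega_1$.

Fix $y_\perp$, and let a prime denote differentiation in $t=y_3$. Let $P,n_0,n_1$ be as in Proposition~\ref{prop:local} for the potential $U(y_\perp,\cdot)$. Define
$$
\epsilon=C_2(h^2+N_*/Z),\qquad\mu=(1-\epsilon)\frac{\sqrt{\tilde V}}{\pi h},
$$
with a constant $C_2$ to be fixed. Notice that $\epsilon\to0$ and that $\sqrt\mu$ is Lipschitz with compact support. Following March and Young \cite{MY}, put
$$
M=\frac1{2\pi}\int_{-\pi}^\pi|u_p\rangle\langle u_p|\,dp,\qquad u_p(t)=\sqrt{\mu(t)}\,\exp\Big(ip\int_{-\infty}^t\mu\Big).
$$
The density of $M$ is $\mu$, and Plancherel's theorem in the variable $\int_{-\infty}^t\mu$ shows that $0\le M\le1$. Therefore
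$$
\Gamma_{y_\perp}:=\omega_1P\omega_1+\omega_2M\omega_2
$$
lies between $0$ and $1$. Its energy is
\begin{multline*}
\tr(-h^2\partial_t^2-\tilde V)\Gamma_{y_\perp}=\int\big(\omega_1^2n_1+h^2\omega_1'^2n_0\big)dt\\
+\int\Big(h^2|(\omega_2\sqrt\mu)'|^2+\omega_2^2\big(\tfrac{\pi^2}3h^2\mu^3-\tilde V\mu\big)\Big)dt .
\end{multline*}
Here $\frac{\pi^2}3h^2\mu^3-\tilde V\mu\le(\epsilon^2-\frac23)\tilde V^{3/2}/(\pi h)$. We insert Proposition~\ref{prop:local} and integrate the total derivative in $n_1$ by parts. By \eqref{eq:omega} and \eqref{eq:dom}, the terms of order $h$ add up to $-\frac h{48\pi}V'^2V^{-3/2}1_\Omega$ with an error of at most $C_0h\,\delta^{-5/2}1_{\Omega_T}$, where $C_0$ does not depend on $T$. Consequently,
\begin{multline}\label{eq:fibre}
\frac{h\cE}{2\pi}\int\tr(-h^2\partial_t^2-\tilde V)\Gamma_{y_\perp}dy_\perp\\
\le\esc[\tilde\phi]-\Eg+C_0\cG\int_{\Omega_T}\delta^{-5/2}dy+C(h\cG+\epsilon^2\cE).
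\end{multline}
We fix $T$ so large that $C_0\int_{\Omega_T}\delta^{-5/2}\le\kappa/2$. Notice also that
\begin{equation}\label{eq:eps}
\epsilon^2\cE\le C(h^2\cG+N_*^2/r).
\end{equation}

\noindent{\bf Return to three dimensions.} Let $\Gamma^\ell_{x_\perp}$ be the operator $\Gamma_{x_\perp/\ell}$ transported by the unitary dilation $x_3=\ell t$, and define
$$
\gamma_0=\frac B{2\pi}\int|c_{x_\perp}\rangle\langle c_{x_\perp}|\otimes\Gamma^\ell_{x_\perp}\,dx_\perp .
$$
By \eqref{eq:coh}, $0\le\gamma_0\le\Pi_0$ and $\rho_{\gamma_0}=g*\sigma$, where the convolution is in $x_\perp$ and
$$
\sigma(x):=\frac B{2\pi}\Gamma^\ell_{x_\perp}(x_3,x_3)=\tilde\rho(x)\big(1-\epsilon\,\omega_2^2(x/\ell)+O(h^2)\big),\qquad\tilde\rho:=\frac B{2\pi^2}\sqrt{\tilde\phi}.
$$
In particular $\sigma\le CB\sqrt{Z/(d+r)}$, so $\rho_{\gamma_0}\le C\rho_*$. We have $\int\tilde\rho\le Z+CN_*$ and $\int\tilde\rho\,\omega_2^2(x/\ell)\,dx\ge cZ$, with $c$ depending on $T$. The $O(h^2)$ term does not depend on $C_2$, so the bound on $\tr\gamma_0$ holds if $C_2$ is fixed large enough.

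The energy $\tr(\HA-\tilde\phi)\gamma_0$ is the left side of \eqref{eq:fibre} plus $\int\sigma(\tilde\phi-g*\tilde\phi)$. Since $g$ is even, Taylor's formula, \eqref{eq:der} and \eqref{eq:temp} give $|\tilde\phi-g*\tilde\phi|\le CZB^{-1}(d+r)^{-3}$. The extra term is thus at most
$$
CZ^{3/2}\int(d+r)^{-7/2}dx\le CZ^{3/2}r^{-1/2},
$$
and \eqref{eq:trial2} follows.

Finally write $\rho_{\gamma_0}-\rho=g*(\sigma-\tilde\rho)+g*(\tilde\rho-\rho)+(g*\rho-\rho)$. We have
$$
\|\sigma-\tilde\rho\|_{6/5}^2\le C\epsilon^2\cE,\qquad\|\tilde\rho-\rho\|_{6/5}^2\le CN_*^2/r .
$$
Convolution by $g$ is the Fourier multiplier $e^{-|\xi_\perp|^2/2B}$, and $(1-e^{-s})^2\le s$ for $s\ge0$. Hence
$$
D(g*\rho-\rho)\le CB^{-1}\|\rho\|_2^2\le C\frac Z{B\ell}\,\cG=o(\cG).
$$
Together with \eqref{eq:eps} this proves the last bound in \eqref{eq:trial1}.
\end{proof}

\subsection{End of the proof}~\\
The lower bound in Theorem~\ref{thm:conf} follows from Lemmas~\ref{lem:red} and~\ref{lem:lines} and from \eqref{eq:ESTF}. For the upper bound take $r=r_\nu=B^{-1/2}$ and insert $\gamma_0$, with $C_1=0$, in Lemma~\ref{lem:red}. The functions $\phi$ and $\tilde\phi$ differ only where $d\le r$, and both are at most $CZ/d$. Therefore
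$$
\int|\phi-\tilde\phi|\,\rho_{\gamma_0}+\big|\esc[\phi]-\esc[\tilde\phi]\big|\le CN_*Z/r=CZ^{3/2}B^{1/4}.
$$
The errors $Z^{3/2}r^{-1/2}$ and $N_*^2/r$ obey the same bound, and $Z^{3/2}B^{1/4}\le Z^{-1/60}\cG$ by \eqref{eq:seq}. Since $\kappa$ is arbitrary, Theorem~\ref{thm:conf} is proved.\qed

\section{The higher Landau bands}\label{sec:high}

In this section we choose
\begin{equation}\label{eq:radii}
r=\max(Z/B,1/Z),\qquad r_\nu=4\max(Z_\nu/B,1/Z_\nu).
\end{equation}
Then \eqref{eq:r} holds, $r_\nu\ge4B^{-1/2}$, and $\tilde\phi\le B/2+CZ/\ell\le B$. All errors will be controlled by
\begin{equation}\label{eq:errors}
Z^{3/2}r^{-1/2}\le B\sqrt{Zr}=o(\cG),\qquad N_*^2/r\le N_*Z/\ell=o(Z^2+\cG).
\end{equation}
Indeed, $B\sqrt{Zr}=\cG\sqrt{r/\ell}$. For $B\le Z^2$ we have $N_*Z/\ell=Z^{19/5}B^{-11/10}\le Z^{59/30}$, and for $B\ge Z^2$ we have $N_*Z/\ell=h^3\cG$.

We also fix a partition of unity. Let $\chi_\nu^2+\hat\chi_\nu^2=1$, where $\chi_\nu,\hat\chi_\nu$ are smooth and non-negative, $\chi_\nu=1$ for $|x-X_\nu|\le r_\nu$, $\chi_\nu=0$ for $|x-X_\nu|\ge2r_\nu$, and
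$$
I_\nu:=|\nabla\chi_\nu|^2+|\nabla\hat\chi_\nu|^2\le4r_\nu^{-2}\le B/4 .
$$
Put $\chi_0=\prod_\nu\hat\chi_\nu$ and $I=\sum_\nu I_\nu$. The balls $|x-X_\nu|\le4r_\nu$ are disjoint, so $\chi_0^2+\sum_\nu\chi_\nu^2=1$ and $I\le B/4$.

\subsection{Estimates on commutators}~\\
The following is the weighted commutator estimate of \cite[Section 3.1]{Fo}, adapted to $\tilde\phi$.

\begin{lemma}\label{lem:com}~\\
We have $\big\|[\Pi_0,\tilde\phi]\,(d+r)^2\big\|\le CZB^{-1/2}$.
\end{lemma}

\begin{proof}
The operator acts in each plane $x_3={\rm const}$ separately. Put $s=\sqrt B|x_\perp-x'_\perp|$. By \eqref{eq:der} and \eqref{eq:temp}, its kernel is bounded by
$$
\frac B{2\pi}e^{-s^2/4}\,|\tilde\phi(x)-\tilde\phi(x')|\,(d(x')+r)^2\le C\frac Z{\sqrt B}\,Be^{-s^2/4}s(1+s)^2 .
$$
The Schur test finishes the proof.
\end{proof}

\begin{prop}\label{prop:outer}~\\
We have $e[\tilde\phi+I]\ge\esc[\tilde\phi]-\Eg-o(\cG)$.
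\end{prop}

\begin{proof}
Since $\Pi_>\tilde\phi\,\Pi_0=-\Pi_>[\Pi_0,\tilde\phi]\Pi_0$, Lemma~\ref{lem:com} and the Cauchy-Schwarz inequality give
$$
\Pi_>\tilde\phi\,\Pi_0+\Pi_0\tilde\phi\,\Pi_>\le\frac B2\Pi_>+C\frac{Z^2}{B^2}\,\Pi_0(d+r)^{-4}\Pi_0 .
$$
Moreover $\Pi_>\tilde\phi\,\Pi_>\le B\Pi_>$ and $I\le2\Pi_0I\Pi_0+\frac B2\Pi_>$. The three terms containing $\Pi_>$ are absorbed by $\HA\ge\Pi_0p_3^2\Pi_0+2B\Pi_>$. As $Z/B\le r$, we obtain
$$
\HA-\tilde\phi-I\ge\Pi_0(p_3^2-\tilde\phi-Q)\Pi_0,\qquad Q:=Cr^2(d+r)^{-4}.
$$
By Lemma~\ref{lem:lines}, $e[\tilde\phi+I]\ge e_\parallel[\tilde\phi+Q]$.

It remains to remove $Q$. Since $Zr\ge1$, we have $\tilde\phi+Q\le CZ/r$. On a field line, a normalised function $u$ in the negative spectral subspace of $p_3^2-\tilde\phi-Q$ therefore satisfies $\|u\|_\infty^2\le\|u'\|_2\le C\sqrt{Z/r}$. The density of the corresponding projection at $x_3$ is the supremum of $|u(x_3)|^2$ over such $u$, so it has the same bound. Using these projections as trial states for $p_3^2-\tilde\phi$, we find
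$$
e_\parallel[\tilde\phi]\le e_\parallel[\tilde\phi+Q]+CB\sqrt{Z/r}\int Q\,dx\le e_\parallel[\tilde\phi+Q]+CB\sqrt{Zr}.
$$
This is where the decay of $Q$ is needed. We conclude by \eqref{eq:errors} and Lemma~\ref{lem:lines}.
\end{proof}

\subsection{The contribution of a nucleus}~\\
Let $\Theta_\nu(x)=\theta((x-X_\nu)/4r_\nu)$, and define
$$
v_\nu=\Theta_\nu\phi,\qquad\tilde v_\nu=\Theta_\nu\tilde\phi .
$$
Let $v_\nu^0,\tilde v_\nu^0$ be the functions obtained when $\phi$ is replaced by $Z_\nu/|x-X_\nu|$, both here and in \eqref{eq:tildephi}. A magnetic translation and a dilation by $Z_\nu$ turn the charge into $1$, the field into $b=B/Z_\nu^2$, and the radius $r_\nu$ into $4\max(1/b,1)$. Hence
\begin{equation}\label{eq:F}
(e-\esc)[v_\nu^0]-(e-\esc)[\tilde v_\nu^0]=Z_\nu^2F(B/Z_\nu^2),
\end{equation}
with a function $F:(0,\infty)\to\R$ that depends only on the choice of $\theta$.

For a real function $v$ supported in $|x-X_\nu|\le4r_\nu$, put $\|v\|_*=\sup|x-X_\nu||v(x)|/Z$. Let $\cI=B(Zr)^{3/2}$.

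\begin{lemma}\label{lem:lip}~\\
On every $\|\cdot\|_*$-bounded set, $e$ and $\esc$ are bounded by $C\cI$ and are Lipschitz with constant $C\cI$.
\end{lemma}

\begin{proof}
By \eqref{eq:LT} and $Z\le Br$, we have $0\ge e[v]\ge-C(\cI+Z^{5/2}r^{1/2})\ge-C\cI$. The bound on $\esc$ is immediate. Both functionals are concave, so a bound on a ball implies the Lipschitz estimate on the ball of half the radius.
\end{proof}

By Lemma~\ref{lem:V}, $\phi-Z_\nu/|x-X_\nu|=O(Z/\ell)$ near $X_\nu$. Thus $\|v_\nu-v_\nu^0\|_*$ and $\|\tilde v_\nu-\tilde v_\nu^0\|_*$ are $O(r/\ell)$, while $\|I_\nu\|_*\le C/(Zr)$. Now $\cI r/\ell=N_*Z/\ell$ and $\cI/(Zr)=B\sqrt{Zr}$. Furthermore, $\esc[\phi]-\esc[\tilde\phi]=\sum_\nu(\esc[v_\nu]-\esc[\tilde v_\nu])$. So Lemma~\ref{lem:lip} and \eqref{eq:errors} give
\begin{gather}
e[v_\nu+I_\nu]=e[v_\nu]+o(\cG),\label{eq:in1}\\
\esc[\tilde\phi]+\sum_\nu\big(e[v_\nu]-e[\tilde v_\nu]\big)=\esc[\phi]+\sum_\nu Z_\nu^2F(B/Z_\nu^2)+o(Z^2+\cG).\label{eq:in2}
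\end{gather}

\subsection{Splitting the energy}

\begin{thm}\label{thm:split}~\\
Along every sequence satisfying \eqref{eq:seq},
$$
\EQ=\ES-\Eg+\sum_\nu Z_\nu^2F(B/Z_\nu^2)+o(Z^2+\cG).
$$
\end{thm}

\begin{proof}
Given density matrices $\gamma_0,\gamma_1,\dots,\gamma_K$, we exchange their parts near the nuclei:
$$
\gamma_0'=\chi_0\gamma_0\chi_0+\sum_\nu\chi_\nu\gamma_\nu\chi_\nu,\qquad\gamma_\nu'=\hat\chi_\nu\gamma_\nu\hat\chi_\nu+\chi_\nu\gamma_0\chi_\nu .
$$
These are again density matrices. Write $\rho_j,\rho_j'$ for the densities of $\gamma_j,\gamma_j'$. By the IMS formula, the exchange increases the total kinetic energy by
$$
{\mathcal L}=\sum_\nu\int I_\nu(\rho_0+\rho_\nu)=\sum_\nu\int I_\nu(\rho_0'+\rho_\nu').
$$
For the potential energy we distinguish three regions. If $|x-X_\nu|\le r_\nu$, then $\rho_0$ and $\rho_\nu$ are interchanged, $\phi=v_\nu$ and $\tilde\phi=\tilde v_\nu$. If $r_\nu\le|x-X_\nu|\le2r_\nu$, then $\rho_0+\rho_\nu$ is preserved and all four potentials agree. Elsewhere the densities are unchanged, $\phi=\tilde\phi$ and $v_\nu=\tilde v_\nu$. With the notation ${\mathcal F}(v,\gamma)=\tr(\HA-v)\gamma$, we therefore have
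\begin{align}
{\mathcal F}(\tilde\phi,\gamma_0')+\sum_\nu{\mathcal F}(v_\nu,\gamma_\nu')&={\mathcal F}(\phi,\gamma_0)+\sum_\nu{\mathcal F}(\tilde v_\nu,\gamma_\nu)+{\mathcal L},\label{eq:swap1}\\
{\mathcal F}(\phi,\gamma_0')+\sum_\nu{\mathcal F}(\tilde v_\nu,\gamma_\nu')&={\mathcal F}(\tilde\phi,\gamma_0)+\sum_\nu{\mathcal F}(v_\nu,\gamma_\nu)+{\mathcal L}.\label{eq:swap2}
\end{align}

\noindent{\bf Lower bound.} We move ${\mathcal L}$ to the left side of \eqref{eq:swap1} and minimise over the $\gamma_j$:
$$
e[\phi]+\sum_\nu e[\tilde v_\nu]\ge e[\tilde\phi+I]+\sum_\nu e[v_\nu+I_\nu].
$$
Proposition~\ref{prop:outer}, \eqref{eq:in1} and \eqref{eq:in2} give
$$
e[\phi]\ge\esc[\phi]-\Eg+\sum_\nu Z_\nu^2F(B/Z_\nu^2)-o(Z^2+\cG).
$$
The lower bound on $\EQ$ follows from Lemma~\ref{lem:red} and \eqref{eq:ESTF}.

\noindent{\bf Upper bound.} Choose $\gamma_\nu$ with ${\mathcal F}(v_\nu,\gamma_\nu)\le e[v_\nu]+1$. Then
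$$
\tr\HA\gamma_\nu\le2-e[2v_\nu]\le C\cI=CB^{-2}\rho_*^3r^3 .
$$
Since $\rho_*\le B^{3/2}$, we have $\min(B^{-2}s^3,s^{5/3})\ge B^{-2}\rho_*^{4/3}s^{5/3}$ for $s\ge\rho_*$. So \eqref{eq:LTkin} shows that the integral of $\rho_\nu^{5/3}$ over the ball $|x-X_\nu|\le2r_\nu$ is at most $C\rho_*^{5/3}r^3$. By H\"older's inequality, the norms on this ball satisfy
\begin{equation}\label{eq:ball}
\|\rho_\nu\|_1\le CN_*,\qquad\|\rho_\nu\|_{6/5}^2\le CN_*^2/r .
\end{equation}

Take $\gamma_0$ from Proposition~\ref{prop:trial}, with $C_1$ so large that \eqref{eq:ball} implies $\tr\gamma_0'\le Z$. Since $\rho_0\le C\rho_*$, bounds of the form \eqref{eq:ball} also hold for $\rho_0$. As $\rho_0'-\rho_0=\sum\chi_\nu^2(\rho_\nu-\rho_0)$, we get
$$
D(\rho_0'-\rho)\le2\kappa\cG+CN_*^2/r,\qquad{\mathcal L}\le CN_*r^{-2}=CB\sqrt{Zr}.
$$
By \eqref{eq:swap2},
$$
{\mathcal F}(\phi,\gamma_0')\le{\mathcal F}(\tilde\phi,\gamma_0)+\sum_\nu\big(e[v_\nu]+1-e[\tilde v_\nu]\big)+{\mathcal L}.
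$$
We insert $\gamma_0'$ in Lemma~\ref{lem:red} and use \eqref{eq:trial2}, \eqref{eq:errors}, \eqref{eq:in2} and \eqref{eq:ESTF}. This gives the upper bound with the error $3\kappa\cG+o(Z^2+\cG)$, and $\kappa>0$ is arbitrary.
\end{proof}

\section{Calculation of $F$}\label{sec:F}

We first compare the two Thomas-Fermi energies.

\begin{lemma}\label{lem:MTF}~\\
Under the assumption \eqref{eq:seq}, $\EM=\ES-c_*\sum_\nu Z_\nu^3B^{-1/2}+O(Z^{59/30})$.
\end{lemma}

\begin{proof}
Put $N_1=Z^3B^{-3/2}$, so that $N_1Z/\ell\le Z^{59/30}$. The functional in \eqref{eq:MTF} equals
$$
\int\big(\tau_B(\sigma)-\phi\sigma\big)dx+D(\sigma-\rho)-D(\rho).
$$
By the definition of $\tau_B$, it is at least $-\int P_B(\phi)-D(\rho)=\ES-\int P_B^>(\phi)$.

For an upper bound let $\rho^>=(P_B^>)'(\phi)$. The derivative $(P_B^>)'(v)$ vanishes for $v\le2B$ and is at most $Cv^{3/2}$. Hence $\rho^>\le C(Z/d)^{3/2}1_{\{d\le Z/B\}}$, and
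$$
\int\rho^>\le CN_1,\qquad D(\rho^>)\le CN_1^2B/Z\le CN_1Z/\ell .
$$
Thus $\sigma=(1-\epsilon)(\rho+\rho^>)=(1-\epsilon)P_B'(\phi)$ is admissible for some $\epsilon=O(N_1/Z)$. By convexity, $\tau_B(\sigma)-\phi\sigma\le-(1-\epsilon)P_B(\phi)$. Both $\int P_B(\phi)$ and $D(\rho)$ are $O(\cE)$, so
$$
\EM=\ES-\int P_B^>(\phi)\,dx+O(N_1Z/\ell).
$$
Replacing $\phi$ by $Z_\nu/|x-X_\nu|$ in the ball $|x-X_\nu|\le Z/B$ changes the integral by $O(N_1Z/\ell)$, by the same bound on $(P_B^>)'$. Finally, since $\int_0^1s^{1/2}(1-s)^{3/2}ds=\pi/16$,
$$
\int P_B^>\Big(\frac{Z_\nu}{|x|}\Big)dx=\frac{2B}{3\pi^2}\sum_{j\ge1}\frac{\pi^2}4\frac{Z_\nu^3}{(2jB)^{3/2}}=c_*\frac{Z_\nu^3}{\sqrt B}.
$$
This proves the lemma.
\end{proof}

The function $F$ depends on the charge and the field only through $b=B/Z^2$. Every small $b$ can be realised by an atom for which Theorem~\ref{thm:Ivrii} resolves the Scott term. This determines $F$ to the required precision.

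\begin{prop}\label{prop:F}~\\
As $b\to0$, $F(b)=-c_*b^{-1/2}+\frac14+o(1)$.
\end{prop}

\begin{proof}
Given $b=b_n\to0$, consider the neutral atom with $Z=\lceil b^{-10/3}\rceil$ and $B=bZ^2$. Then $B/Z^{17/10}\to1$. So \eqref{eq:seq} holds, and both $\cG$ and $Z^{4/3}(Z+B)^{1/3}$ are $o(Z^2)$. Theorem~\ref{thm:split} and Lemma~\ref{lem:MTF} give
$$
\EQ-\EM=Z^2\big(F(b)+c_*b^{-1/2}\big)+o(Z^2).
$$
By Theorem~\ref{thm:Ivrii}, the left side is $\frac14Z^2+o(Z^2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]~\\
By Lemma~\ref{lem:MTF} it suffices to prove \eqref{eq:main2}. Passing to subsequences, we may assume that either $B/Z^2\to0$ or $B\ge cZ^2$. In the first case we combine Theorem~\ref{thm:split} with Proposition~\ref{prop:F}. In the second case Lemma~\ref{lem:lip} gives $Z_\nu^2|F(B/Z_\nu^2)|\le C\cI\le CB$, and also $Z^2+Z^3B^{-1/2}\le CB$. Since $B=h\cG=o(\cG)$, the result again follows from Theorem~\ref{thm:split}.
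\end{proof}

For $B\gg Z^{24/13}$ we have $Z^2+\cI\le C(B+Z^3B^{-1/2})=o(\cG)$, so Proposition~\ref{prop:F} is not needed there.

\begin{proof}[Proof of Corollary~\ref{cor:atom}]~\\
For $B\le Z^{5/3}$ the statement follows from Theorem~\ref{thm:Ivrii}, whose remainder is then $o(Z^2)$. For $B\ge Z^{5/3}$ we use Theorem~\ref{thm:main}. The atomic potential $V$ is radial by uniqueness and non-increasing by Gauss' law, so $\Omega$ is a punctured ball. By \eqref{eq:grad} and \eqref{eq:vol},
$$
\Eg=\frac{\cG}{96\pi^2}\cdot\frac13\cdot\frac4\pi\cdot\frac{4\pi}3R_0^3=\frac{R_0^3}{54\pi^2}\,\cG ,
$$
as claimed.
\end{proof}

\appendix
\section{Estimates on the Thomas-Fermi potential}\label{app}

Here we prove Lemma~\ref{lem:V}. The estimates near $\partial\Omega$ are of a type known from the free boundary problem of Alt and Phillips \cite{AP}; we include a short argument.

The scaled density lies in $L^1\cap L^3$, so its Coulomb potential is continuous and tends to zero at infinity. This gives the behaviour near $Y_\nu$, and $0\le V\le1/\delta$. Away from the nuclei, \eqref{eq:TF} reads
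\begin{equation}\label{eq:pde}
\Delta V=\tfrac2\pi\sqrt V .
\end{equation}
We will use the following consequence of interior elliptic estimates. If $0\le v\le A$ and $\Delta v=\mu\sqrt v$ in the unit ball, with $0\le\mu\le A$, then $v$ is $C^2$ and
\begin{equation}\label{eq:int}
|\nabla v(0)|+|\nabla^2v(0)|\le C(A).
\end{equation}
Indeed, $v$ is locally Lipschitz, so $\sqrt v$ is locally H\"older continuous and the Schauder estimates apply. Smoothness of $V$ in $\Omega$ follows by iteration.

\medskip\noindent{\bf Compact support.}
The function $V_0(y)=(10\pi)^{-2}|y-y_0|^4$ solves \eqref{eq:pde}. For large $|y_0|$ we have $V\le V_0$ on the sphere $|y-y_0|=1$. Since $V-V_0$ is subharmonic where it is positive, $V\le V_0$ inside the sphere. Thus $V(y_0)=0$.

\medskip\noindent{\bf Near the nuclei.}
Fix $s_0>0$ so small that $V\ge c/\delta$ for $\delta\le4s_0$. For $y$ in this region, apply \eqref{eq:int} to $v(x)=sV(y+sx)$ with $s=\delta(y)/2$. This gives $|\nabla^jV(y)|\le C\delta(y)^{-1-j}$ for $j=1,2$, and hence \eqref{eq:V}.

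\medskip\noindent{\bf Away from the nuclei.}
Let $\delta(y)\ge4s_0$, and put $M(s)=s^{-4}\sup_{|y'-y|\le s}V(y')$. Then $M\le C$ on $[s_0,2s_0]$. For $s\le s_0$ the inhomogeneous Harnack inequality gives
$$
\sup_{|y'-y|\le s}V(y')\le CV(y)+Cs^2\sup_{|y'-y|\le2s}\sqrt{V(y')}.
$$
If also $s\ge V(y)^{1/4}$, this implies
$$
M(s)\le C+C\sqrt{M(2s)}\le C'+\tfrac12M(2s).
$$
By iteration, $M(s)\le C$ for all such $s>0$. We apply \eqref{eq:int} to $v(x)=s^{-4}V(y+sx)$ with $s=\min(V(y)^{1/4},s_0)$, or with $s\to0$ if $V(y)=0$. The result is $|\nabla V|\le CV^{3/4}$ and $|\nabla^2V|\le CV^{1/2}$ at $y$. As $\delta$ is bounded on $\supp V$, this proves \eqref{eq:V}.

\medskip\noindent{\bf The volume identity.}
For $\epsilon>0$, \eqref{eq:pde} gives
$$
\operatorname{div}\frac{\nabla V}{\sqrt{V+\epsilon}}=\frac2\pi\sqrt{\frac V{V+\epsilon}}-\frac{|\nabla V|^2}{2(V+\epsilon)^{3/2}} .
$$
The vector field has compact support, and its flux through a small sphere of radius $s$ around a nucleus is $O(s^{1/2})$. So the right side has integral zero. Letting $\epsilon\to0$, we obtain \eqref{eq:vol} by monotone convergence.\qed

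\end{document}
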